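\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Lloc}{\mathcal{L}_{\mathrm{loc}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Approximating Group Algebras by $C^*$-Algebras with the Lifting Property}
\author{Claude}
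\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L85, 22D55}

\begin{abstract}
We show that a separable exact $C^*$-algebra need not be an inductive limit of separable $C^*$-algebras with the local lifting property. The simple algebra $C^*_r(\SL_5(\Z))$ is an example, and so are its tensor product with $\mathcal O_2$ and all completions of the group ring that dominate it. The conclusion persists if one allows iterated limits and homotopy domination. The obstruction is a function on the circle which lifting forces to be continuous and which property (T) forces to omit an interval of values. We end with an application to Blackadar's problem on inductive limits of semiprojective $C^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra has the lifting property (LP) if completely positive contractions from it into a quotient can always be lifted. Choi and Effros proved that separable nuclear $C^*$-algebras have this property \cite{CE}. Kirchberg proved it for the full $C^*$-algebras of countable free groups, and introduced the weaker local lifting property (LLP) \cite{Kir}. Both properties fail for many familiar algebras. Ioana, Spaas and Wiersma showed, for instance, that $C^*(\SL_n(\Z))$ fails the LLP when $n\geq 3$ \cite{ISW}. A recent account is given in \cite{FW}.

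An algebra that lacks a lifting property can often be approximated by algebras that have it. In 1985 Blackadar asked whether every separable $C^*$-algebra is an inductive limit of semiprojective ones \cite{Bla}; this is Problem LXXXVIII(1) of \cite{STW}. Loring and Shulman proved that every separable cone is an inductive limit of projective $C^*$-algebras \cite{LS}, and Thiel extended this to all algebras of trivial shape \cite{Th1}. For completely positive liftings more is known. Enders and Shulman proved that the soft tori have the LP, and that $C^*(\F_n\times\F_n)$ and all separable suspensions are inductive limits of algebras with the LP \cite{ES}. The LLP itself fails for cones over algebras without it \cite{ES}, and by a recent theorem of Roydor it fails for $C^*(\F_2\times\F_2)$ (see \cite[\S1]{Bun}). Thus the failure of lifting is not by itself an obstacle to approximation.

These results leave open whether the algebras of \cite{ISW}, or indeed all separable $C^*$-algebras, are inductive limits of algebras with the LP. In this paper we show that the answer is no, even for exact algebras and even for the LLP.

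Let $\LL$ be the smallest class of separable $C^*$-algebras that contains those with the LP, is closed under sequential inductive limits, and contains every algebra homotopy dominated by one of its members. No condition is placed on the connecting maps. Define $\Lloc\supseteq\LL$ in the same way using the LLP. By a \emph{group algebra} of a countable group $G$ we mean a completion of $\C[G]$ in a $C^*$-norm that dominates the reduced norm.

\begin{theorem*}
Let $A$ be a group algebra of a countable group $G$, and let $C$ be a separable $C^*$-algebra containing a nonzero projection.
\begin{enumerate}
\item If $G$ contains an icc group $H$ with property (T) such that $H^2(H,\Z)$ has an element of infinite order, then $A\otimes C\notin\LL$.
\item If $G$ contains $\Z^4\rtimes\Sp_4(\Z)$, then $A\otimes C\notin\Lloc$.
\end{enumerate}
\end{theorem*}

Here $\otimes$ is the minimal tensor product, and icc means that the group is nontrivial and every nontrivial conjugacy class is infinite. Part (1) applies to $\SL_n(\Z)$ for $n\geq3$, and part (2) applies for $n\geq 5$. We obtain algebras outside $\Lloc$ that are simple and exact, and others that are residually finite-dimensional. Taking $C=\mathcal O_2$ shows that the obstruction is invisible to $K$-theory. By \cite{ES} it disappears on taking a suspension.

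Our starting point is the idea of \cite{ISW} that projective representations with nearly trivial cocycle can be played against property (T). For $C^*(H)$ it is enough to make the cocycle slightly nontrivial. An approximating algebra, however, may accommodate all cocycles close to the trivial one, so a local argument gives no contradiction. We therefore follow a whole circle of cocycles. To an approximate representation $x$ of $H$ in an algebra $B$ we attach an energy $e(x,\theta)$, $\theta\in\T$. It measures how well a completely positive map on $B$ can carry $x$ to the regular representation twisted by $\theta$. The energy is small at $\theta=1$ and large at $\theta=-1$. Property (T) shows that it omits an interval of intermediate values, while lifting makes it continuous. The persistence of the spectral gap for approximate representations, which we use here, is due to Manuilov and You \cite{MY}. Its use as a homotopy invariant is related to work of Manuilov and Thomsen \cite{MT}.

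We do not decide Blackadar's problem, because we do not show that semiprojective algebras have the LLP. What we obtain is a restriction on any positive solution. In an inductive system with limit $C^*(\SL_5(\Z))$, almost all terms fail the LLP and have $K_0$-groups of infinite rank.

The paper is arranged as follows. In \S\ref{liftsec} we state the lifting theorems that we need, and in \S\ref{Tsec} we collect facts about property (T) and twisted group factors. The energy is defined and studied in \S\ref{energysec}. We prove the theorem and give examples in \S\ref{limitsec}, and we turn to semiprojectivity in \S\ref{semisec}.

\section{Lifting Preliminaries}\label{liftsec}

Homomorphisms between $C^*$-algebras preserve adjoints but need not be unital. We write $B^+$ for $B$ with a new unit adjoined, and $\beta^+$ for the unital extension of a homomorphism $\beta$. We abbreviate ``unital completely positive'' to ucp. An algebra $A$ is \emph{homotopy dominated} by $B$ if there are homomorphisms $\beta:A\to B$ and $\gamma:B\to A$ such that $\gamma\circ\beta$ is homotopic to the identity.

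\begin{definition}
A $C^*$-algebra $B$ has the \emph{LP} if, for every unital $C^*$-algebra $D$ and every ideal $J$ of $D$, each ucp map $B^+\to D/J$ lifts to a ucp map $B^+\to D$. It has the \emph{LLP} if the restriction of each such map to each finite-dimensional operator system has a ucp lift.
\end{definition}

See \cite[\S13.1]{BO} for equivalent formulations. A $C^*$-algebra is \emph{QWEP} if it is a quotient of one with the weak expectation property. We need only the following facts, which are due to Kirchberg \cite{Kir}; see also \cite[Corollary 3.12 and Proposition 4.1]{Oz}.

\begin{lemma}\label{qwep}
\begin{enumerate}
\item Matrix algebras are QWEP. The class of QWEP algebras is closed under bounded products, under quotients, and under passing to the range of a conditional expectation.
\item If $B$ is separable and has the LLP, and $D$ is unital and QWEP, then every ucp map $B^+\to D/J$ has a ucp lift $B^+\to D$.
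\end{enumerate}
\end{lemma}

The tracial ultraproduct $\prod_\omega M_i$ of tracial von Neumann algebras is a quotient of the bounded product $\prod_iM_i$. Each of its von Neumann subalgebras is the range of a trace-preserving conditional expectation. Hence, if every $M_i$ is QWEP, so is every von Neumann subalgebra of $\prod_\omega M_i$.

\section{Preliminaries on Property (T)}\label{Tsec}

Let $\Gamma$ be a countable group with property (T) and let $S$ be a finite generating set. Let $N$ be the kernel of the map onto $\Gamma$ from the free group on $S$. If $u=(u_s)_{s\in S}$ is a tuple of unitaries in a unital $C^*$-algebra, we write $u(w)$ for the value of a word $w$, and we put
\[
\Delta(u)=\sum_{s\in S}(1-u_s)^*(1-u_s)=\sum_{s\in S}(2-u_s-u_s^*).
\]
By property (T) there is $\kappa>0$ such that, for every unitary representation $\pi$ of $\Gamma$,
\begin{equation}\label{kazhdan}
\Delta(\pi)\geq 2\kappa\quad\text{on the orthogonal complement of the invariant vectors.}
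\end{equation}
In particular $\spec\Delta(\pi)\subseteq\{0\}\cup[2\kappa,\infty)$.

\begin{definition}
Let $R\subseteq N$ be finite and let $\eps>0$. A tuple $u$ of unitaries is an \emph{$(R,\eps)$-representation} if $\|u(r)-1\|<\eps$ for all $r\in R$.
\end{definition}

The next lemma is a qualitative form of the spectral gap of \cite{MY}.

\begin{lemma}\label{gap}
For every $\alpha\in(0,\kappa)$ there are $R$ and $\eps$ such that $\spec\Delta(u)\cap[\alpha,\kappa]=\emptyset$ for every $(R,\eps)$-representation $u$ in every unital $C^*$-algebra.
\end{lemma}

\begin{proof}
Suppose not. Since $N$ is countable, there are tuples $u^k$ in unital algebras $D_k$ with $\|u^k(r)-1\|\to0$ for every $r\in N$, and points $t_k\in\spec\Delta(u^k)\cap[\alpha,\kappa]$. We may assume that $t_k\to t$. The tuples define a unitary representation $u$ of $\Gamma$ in $\prod D_k/\bigoplus D_k$, and $\Delta(u)-t$ is invertible by \eqref{kazhdan}. Thus $\Delta(u^k)-t$ is invertible for large $k$, with uniformly bounded inverse. Then $\Delta(u^k)-t_k$ is invertible for large $k$, which is a contradiction.
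\end{proof}

\begin{definition}
A \emph{Kazhdan extension} of an icc group $H$ is a central extension
\[
1\longrightarrow\Z\longrightarrow\Gamma\longrightarrow H\longrightarrow1
\]
in which $\Gamma$ has property (T). We denote the generator of $\Z$ by $z$.
\end{definition}

We shall use Serre's theorem that a central extension of a discrete group with property (T) has property (T), provided that its abelianization is finite \cite[Theorem 1.7.11]{BHV}.

\begin{lemma}\label{serre}
If $H$ is an icc group with property (T), then every element of infinite order in $H^2(H,\Z)$ defines a Kazhdan extension of $H$.
\end{lemma}

\begin{proof}
The extension $\Gamma$ is finitely generated. If its abelianization is infinite, there is a nonzero homomorphism $\chi:\Gamma\to\Z$. Since $H$ has finite abelianization, $m=\chi(z)$ is nonzero. The pushout of the extension along multiplication by $m$ is split by $\chi$, so $m$ annihilates the class. This is impossible, and Serre's theorem applies.
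\end{proof}

Given a Kazhdan extension and $\theta\in\T$, set $\tau_\theta(z^k)=\theta^k$ and $\tau_\theta(g)=0$ for $g\notin\langle z\rangle$. This is a positive definite class function on $\Gamma$. Let $\lambda_\theta$ be its GNS representation and let $M_\theta=\lambda_\theta(\Gamma)''$, with its trace $\tau_\theta$. Then $\lambda_\theta(z)=\theta1$, the algebra $M_\theta$ is a twisted group von Neumann algebra of $H$, and $M_1=L(H)$. The absolute values of the Fourier coefficients of a central element of $M_\theta$ are square summable and constant on the conjugacy classes of $H$. Since $H$ is icc, $M_\theta$ is a factor.

\begin{lemma}\label{ultra}
Suppose that $\theta_i\to\theta$ in $\T$, and let $\omega$ be a free ultrafilter. There is a normal trace-preserving embedding $M_\theta\to\prod_\omega M_{\theta_i}$ that takes $\lambda_\theta(g)$ to the class of $(\lambda_{\theta_i}(g))_i$ for every $g\in\Gamma$.
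\end{lemma}

\begin{proof}
These classes form a unitary representation of $\Gamma$, and the trace of the class belonging to $g$ is $\lim_i\tau_{\theta_i}(g)=\tau_\theta(g)$. The claim follows from the uniqueness of the GNS construction.
\end{proof}

\begin{lemma}\label{heis}
The group $H=\Z^4\rtimes\Sp_4(\Z)$ is icc and has a Kazhdan extension for which every $M_\theta$ is QWEP.
\end{lemma}

\begin{proof}
The group $H$ is a lattice in $\mathbb R^4\rtimes\Sp_4(\mathbb R)$, and so it has property (T) \cite[\S\S1.5, 1.7]{BHV}. An element with nontrivial linear part has infinitely many conjugates under translations. A nonzero translation has infinitely many conjugates under $\Sp_4(\Z)$. Thus $H$ is icc.

Let $\sigma$ be the standard symplectic form on $\Z^4$, and give $\Z^4\times\Z$ the product
\[
(v,k)(w,l)=(v+w,\;k+l+\sigma(v,w)).
\]
The group $\Sp_4(\Z)$ acts on the first coordinate by automorphisms. Let $\Gamma$ be the semidirect product and let $z=(0,1)$. Since $z^2$ is a commutator and $H$ has finite abelianization, $\Gamma$ has finite abelianization. By Serre's theorem $\Gamma$ is a Kazhdan extension.

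For $m\geq1$ the group $\Gamma_m=\Gamma/\langle z^m\rangle$ is residually finite, as one sees by reducing $\Z^4$ and $\Sp_4(\Z)$ modulo multiples of $m$. Therefore $L(\Gamma_m)$ embeds in a tracial ultraproduct of matrix algebras, and is QWEP. Since $L(\Gamma_m)=\bigoplus_{\theta^m=1}M_\theta$, the algebra $M_\theta$ is QWEP whenever $\theta$ is a root of unity. Lemma~\ref{ultra} and the remark after Lemma~\ref{qwep} give the same conclusion for all $\theta$.
\end{proof}

\section{The Energy of an Approximate Representation}\label{energysec}

For this section we fix a Kazhdan extension $\Gamma$ of $H$ and a finite generating set $S$ of $\Gamma$ that contains $z$. We put $n=|S|$.

\begin{definition}
A \emph{tuple over} a $C^*$-algebra $B$ is a family $x=(x_s)_{s\in S}$ of unitaries in $1+B\subseteq B^+$ with $x_z=1$. For $\theta\in\T$ and a ucp map $\varphi:B^+\to M_\theta$, put
\[
E(\varphi)=\sum_{s\in S}\Big(1-\re\tau_\theta\big(\varphi(x_s)\lambda_\theta(s)^*\big)\Big).
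\]
The \emph{energy} $e(x,\theta)$ is the infimum of $E(\varphi)$ over all such $\varphi$.
\end{definition}

\begin{lemma}\label{basic}
Let $x$ and $y$ be tuples over $B$.
\begin{enumerate}
\item $e(x,-1)\geq2$.
\item $|e(x,\theta)-e(y,\theta)|\leq\sum_s\|x_s-y_s\|$.
\item If $\beta:B\to C$ is a homomorphism, then $e(x,\theta)\leq e(\beta^+(x),\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every summand of $E(\varphi)$ is nonnegative, and the summand belonging to $z$ is $1-\re\theta$. This gives (1). Part (2) holds because ucp maps are contractive, and (3) follows by composing ucp maps with $\beta^+$.
\end{proof}

The following proposition is the main step. It makes no assumption on $B$.

\begin{proposition}\label{jump}
There are a finite set $R\subseteq N$ and numbers $\eps>0$ and $c\in(0,1]$ with the following property. If a tuple $x$ over a $C^*$-algebra $B$ is an $(R,\eps)$-representation, then
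\[
e(x,\theta)\notin(c/2,\,c)\qquad\text{for all }\theta\in\T.
\]
\end{proposition}

\begin{proof}
Put $c=\min(1,\kappa/2)$. Choose $\alpha\in(0,\kappa)$ so small that, with $d_0=(2n\sqrt\alpha/\kappa)^{1/2}$,
\begin{equation}\label{alpha}
\alpha/2+n(2d_0+d_0^2)\leq c/2 .
\end{equation}
Take $R$ and $\eps$ from Lemma~\ref{gap}. Fix $\theta$, and drop it from the notation $M_\theta$, $\tau_\theta$, $\lambda_\theta$. Given a ucp map $\varphi:B^+\to M$ with $E(\varphi)<c$, we shall construct a ucp map $\psi:B^+\to M$ with $E(\psi)\leq c/2$.

Let $\Hi$ be the separated completion of $B^+\odot L^2(M)$ for the form
\[
\langle b\otimes\zeta,\;b'\otimes\zeta'\rangle=\langle\varphi(b'^*b)\zeta,\zeta'\rangle .
\]
It carries a unital representation $\pi$ of $B^+$ and a commuting normal right action of $M$. Define unitaries $u_s$ on $\Hi$ by
\[
u_s\zeta=\pi(x_s)\,\zeta\,\lambda(s)^*.
\]
Right multiplication by $\lambda(g)^*$ is a representation of $\Gamma$ that commutes with $\pi$. Hence $u(r)=\pi(x(r))$ for $r\in N$, and $u$ is an $(R,\eps)$-representation. The unit vector $\xi=1\otimes1$ satisfies
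\[
\langle\Delta(u)\xi,\xi\rangle=2E(\varphi)<\kappa .
\]
By Lemma~\ref{gap} the spectrum of $\Delta(u)$ meets $[0,\alpha)$. So there is a unit vector $\eta\in\Hi$ with
\begin{equation}\label{eta}
\sum_{s\in S}\|u_s\eta-\eta\|^2\leq\alpha .
\end{equation}

Let $h\in L^2(M)$ be the positive unit vector such that $\langle\eta m,\eta\rangle=\tau(h^2m)$ for $m\in M$. We first show that $h$ is close to $1$. For $s\in S$ we have
\[
\langle(u_s\eta)m,u_s\eta\rangle=\langle\eta\,\lambda(s)^*m\lambda(s),\eta\rangle=\tau\big(\lambda(s)h^2\lambda(s)^*m\big).
\]
The Powers--St{\o}rmer inequality and \eqref{eta} now give
\[
\|\lambda(s)h\lambda(s)^*-h\|_2^2\leq\|\lambda(s)h^2\lambda(s)^*-h^2\|_1\leq2\|u_s\eta-\eta\|\leq2\sqrt\alpha .
\]
Since $M$ is a factor, the invariant vectors for the conjugation representation of $\Gamma$ on $L^2(M)$ are the scalars. By \eqref{kazhdan},
\[
2\kappa\,\|h-\tau(h)1\|_2^2\leq2n\sqrt\alpha .
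\]
Put $d=\|h-1\|_2$. Because $0\leq\tau(h)\leq1$,
\[
d^2=2-2\tau(h)\leq2\big(1-\tau(h)^2\big)=2\|h-\tau(h)1\|_2^2\leq d_0^2 .
\]

For $m\in M$ we have $\|hm\|_2^2=\tau(h^2mm^*)=\|\eta m\|^2$. Thus there is a partial isometry $V:L^2(M)\to\Hi$ with initial space $\overline{hM}$ such that $V(hm)=\eta m$, and $V$ commutes with the right actions of $M$. It follows that $V^*\pi(b)V\in M$ for every $b\in B^+$. Choose a state $\rho$ on $B^+$, and define a ucp map $\psi:B^+\to M$ by
\[
\psi(b)=V^*\pi(b)V+\rho(b)(1-V^*V).
\]
Let $\zeta=V1$. Then $\|\zeta\|\leq1$ and $\|\zeta-\eta\|=\|V(1-h)\|\leq d$. Moreover,
\[
\tau\big(V^*\pi(x_s)V\lambda(s)^*\big)=\langle u_s\zeta,\zeta\rangle,
\qquad
\tau(1-V^*V)=\|(1-V^*V)(1-h)\|_2^2\leq d^2 .
\]
Consequently
\[
1-\re\tau\big(\psi(x_s)\lambda(s)^*\big)\leq1-\re\langle u_s\eta,\eta\rangle+2d+d^2=\tfrac12\|u_s\eta-\eta\|^2+2d+d^2 .
\]
Summing over $S$ and using \eqref{eta} and \eqref{alpha}, we obtain $E(\psi)\leq c/2$.
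\end{proof}

\begin{proposition}\label{continuous}
Let $B$ be separable. Suppose either that $B$ has the LP, or that $B$ has the LLP and every $M_\theta$ is QWEP. Then $\theta\mapsto e(x,\theta)$ is continuous for every tuple $x$ over $B$.
\end{proposition}

\begin{proof}
It is enough to show that $\lim_\omega e(x,\theta_i)=e(x,\theta)$ whenever $\theta_i\to\theta$ and $\omega$ is a free ultrafilter. Use Lemma~\ref{ultra} to regard $M_\theta$ as a subalgebra of $\prod_\omega M_{\theta_i}$, and let $P$ be the trace-preserving conditional expectation onto it.

Choose ucp maps $\varphi_i:B^+\to M_{\theta_i}$ with $E(\varphi_i)\leq e(x,\theta_i)+1/i$. Together they define a ucp map $\varphi_\omega$ into the ultraproduct. Since $P$ is an $M_\theta$-bimodule map that preserves the trace, $E(P\circ\varphi_\omega)=\lim_\omega E(\varphi_i)$. Therefore $e(x,\theta)\leq\lim_\omega e(x,\theta_i)$.

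Conversely, let $\varphi:B^+\to M_\theta\subseteq\prod_\omega M_{\theta_i}$ be ucp. By the LP in the first case, and by Lemma~\ref{qwep} in the second, $\varphi$ has a ucp lift $(\varphi_i):B^+\to\prod_iM_{\theta_i}$. Then
\[
\lim_\omega e(x,\theta_i)\leq\lim_\omega E(\varphi_i)=E(\varphi).
\]
Taking the infimum over $\varphi$ completes the proof.
\end{proof}

We now fix $R$, $\eps$ and $c$ as in Proposition~\ref{jump}.

\begin{definition}
A $C^*$-algebra $B$ is \emph{obstructed} if some tuple $x$ over $B$ is an $(R,\eps)$-representation and satisfies $e(x,1)<c$.
\end{definition}

\begin{theorem}\label{nolift}
A separable obstructed $C^*$-algebra does not have the LP. If every $M_\theta$ is QWEP, then it does not have the LLP.
\end{theorem}

\begin{proof}
Let $x$ be as in the definition. Then $e(x,1)\leq c/2$ by Proposition~\ref{jump}, and $e(x,-1)\geq2>c$ by Lemma~\ref{basic}. If the algebra had the lifting property in question, then $e(x,\cdot)$ would be continuous on the connected space $\T$ by Proposition~\ref{continuous}. It would then take a value in $(c/2,c)$, contrary to Proposition~\ref{jump}.
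\end{proof}

\section{Inductive Limits}\label{limitsec}

We keep the notation of the previous section. Unlike the failure of the LLP, being obstructed passes from a limit to the terms of the system.

\begin{lemma}\label{liftunit}
Let $B=\varinjlim B_k$, with canonical maps $\beta_k:B_k\to B$. Let $x$ be an $(R,\eps)$-representation consisting of unitaries in $1+B$, and let $\delta>0$. For all large $k$ there is an $(R,\eps)$-representation $y$ consisting of unitaries in $1+B_k$ such that $\|\beta_k^+(y_s)-x_s\|<\delta$ for all $s$. We may take $y_s=1$ whenever $x_s=1$.
\end{lemma}

\begin{proof}
Approximate each $x_s$ by the image of an element of some $1+B_k$, choosing $1$ when $x_s=1$. The norm of the image of an element in $B^+$ is the limit of the norms of its images in the algebras $B_l^+$. So at a later stage the chosen elements are as nearly unitary as we wish, and we replace them by the unitary parts of their polar decompositions. These still have scalar part $1$. If the approximation is close enough, their images in $B^+$ satisfy the finitely many strict inequalities that define an $(R,\eps)$-representation. The same inequalities then hold at all sufficiently late stages.
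\end{proof}

\begin{proposition}\label{permanence}
\begin{enumerate}
\item If $\varinjlim B_k$ is obstructed, then $B_k$ is obstructed for all large $k$.
\item If $A$ is obstructed and is homotopy dominated by $B$, then $B$ is obstructed.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $x$ be an $(R,\eps)$-representation over the limit with $e(x,1)<c$. Apply Lemma~\ref{liftunit} with $n\delta<c-e(x,1)$. By Lemma~\ref{basic}, the resulting tuple $y$ satisfies $e(y,1)\leq e(\beta_k^+(y),1)<c$.

For (2), let $x$ be such a tuple over $A$. Let $\beta:A\to B$ and $\gamma:B\to A$ be homomorphisms, and let $(\gamma_t)_{t\in[0,1]}$ be a homotopy from the identity to $\gamma\circ\beta$. Each $\gamma_t^+(x)$ is an $(R,\eps)$-representation. The function $t\mapsto e(\gamma_t^+(x),1)$ is continuous by Lemma~\ref{basic}, is less than $c$ at $t=0$, and omits $(c/2,c)$. Hence it is at most $c/2$ throughout. Thus $\beta^+(x)$ is an $(R,\eps)$-representation with
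\[
e(\beta^+(x),1)\leq e(\gamma_1^+(x),1)<c. \qedhere
\]
\end{proof}

\begin{lemma}\label{groups}
Let $A$ be a group algebra of a countable group $G\supseteq H$, and let $C$ contain a nonzero projection. Then $A\otimes C$ is obstructed.
\end{lemma}

\begin{proof}
Let $p\in C$ be a nonzero projection, and let $\rho$ be a state on $C$ with $\rho(p)=1$. Write $\bar s$ for the image in $H$ of $s\in S$, and put
\[
x_s=1+(\bar s-1_A)\otimes p .
\]
This is a tuple over $A\otimes C$, and $x(r)=1$ for all $r\in N$. Consider the composition
\[
(A\otimes C)^+\longrightarrow A\longrightarrow C^*_r(G)\longrightarrow C^*_r(H)\subseteq M_1
\]
of the unital extension of $\mathrm{id}\otimes\rho$, the quotient map, and the canonical conditional expectation. It is ucp and takes $x_s$ to $\lambda_1(s)$. Hence $e(x,1)=0$.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be a group algebra of a countable group $G$, and let $C$ be a separable $C^*$-algebra containing a nonzero projection. If $G$ contains an icc group $H$ that has a Kazhdan extension, then $A\otimes C\notin\LL$. If in addition every $M_\theta$ is QWEP, then $A\otimes C\notin\Lloc$.
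\end{theorem}

\begin{proof}
By Proposition~\ref{permanence}, the class of separable algebras that are not obstructed is closed under sequential inductive limits and under passing to homotopy dominated algebras. By Theorem~\ref{nolift} it therefore contains $\LL$, and under the additional hypothesis it contains $\Lloc$. By Lemma~\ref{groups} it does not contain $A\otimes C$.
\end{proof}

Together with Lemmas~\ref{serre} and~\ref{heis}, this proves the theorem stated in the introduction.

\begin{example}
The group $G=\SL_5(\Z)$ contains $\Z^4\rtimes\Sp_4(\Z)$ as a group of affine matrices. Hence none of the following algebras lies in $\Lloc$.
\begin{enumerate}
\item The full group algebra $C^*(G)$.
\item The reduced group algebra $C^*_r(G)$, which is simple \cite{BCH} and exact \cite{GHW}.
\item The algebra $C^*_r(G)\otimes\mathcal O_2$, which is simple, exact and purely infinite, and has trivial $K$-theory.
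\item The completion of $\C[G]$ in the direct sum of the regular representations of the finite quotients of $G$. This algebra is residually finite-dimensional. It is a group algebra in our sense because $G$ is residually finite.
\end{enumerate}
\end{example}

\begin{example}
Let $H$ be the principal congruence subgroup of level $3$ in $\SL_3(\Z)$. It has property (T), and it is icc because it and its subgroups of finite index are Zariski dense in a group with no nontrivial real central element. It has a finite classifying space, cohomological dimension $3$ and Euler characteristic $0$ \cite[Chapters VIII, IX]{Bro}. Its first Betti number is $0$ by property (T), and its third is $27$ by \cite{LeS}. So its second Betti number is $26$. It follows that no group algebra of $\SL_n(\Z)$, $n\geq3$, lies in $\LL$.
\end{example}

The soft tori are the universal $C^*$-algebras obtained by relaxing the defining relation of $\Z^2$, and they have the LP \cite{ES}. Our results show that relaxing the relations of a group does not always restore lifting.

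\begin{corollary}
Let $H=\langle X\mid Q\rangle$ be a finitely presented icc group with a Kazhdan extension. Let $B_\delta$ be the universal unital $C^*$-algebra generated by unitaries indexed by $X$, subject to $\|q-1\|\leq\delta$ for $q\in Q$. For all sufficiently small $\delta$ we have $B_\delta\notin\LL$. If $H=\Z^4\rtimes\Sp_4(\Z)$, then $B_\delta\notin\Lloc$ for all sufficiently small $\delta$.
\end{corollary}

\begin{proof}
For $s\in S$ choose a word $w_s$ in $X$ that represents $\bar s$, taking the empty word for $z$. Put $x_s=1+(w_s-1_{B_\delta})$. Under the substitution $s\mapsto w_s$, each $r\in R$ becomes a product of conjugates of elements of $Q^{\pm1}$. Thus $\|x(r)-1\|\leq K\delta$ for a constant $K$ independent of $\delta$. The natural homomorphism $B_\delta\to L(H)$ shows that $e(x,1)=0$. Hence $B_\delta$ is obstructed when $K\delta<\eps$, and we conclude as in Theorem~\ref{main}.
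\end{proof}

\section{Inductive limits of semiprojective algebras}\label{semisec}

A separable $C^*$-algebra $B$ is \emph{semiprojective} if every homomorphism $B\to D/\overline{\bigcup_kJ_k}$, where $(J_k)$ is an increasing sequence of ideals, lifts to some $D/J_k$ \cite{Bla}. Thiel proved that the class of inductive limits of such algebras is closed under shape domination \cite{Th2}. The standard examples of semiprojective algebras include the finite-dimensional algebras, the Cuntz--Krieger algebras, the projective algebras and the full algebras of finitely generated free groups. All of these have the LP and finitely generated $K$-theory. We have seen that the first property cannot always be arranged in an approximating system. Lemma~\ref{gap} shows that the second cannot be arranged either.

\begin{proposition}\label{rank}
Let $G$ be a countable group with property (T) that has infinitely many inequivalent finite-dimensional irreducible unitary representations. If $C^*(G)=\varinjlim B_k$, then $K_0(B_k)$ has infinite rank for all large $k$.
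\end{proposition}

\begin{proof}
We use the notation of \S\ref{Tsec} with $\Gamma=G$, and take $R$ and $\eps$ from Lemma~\ref{gap} with $\alpha=\kappa/4$. Let $\beta_k:B_k^+\to C^*(G)$ be the unital extension of the canonical map. By Lemma~\ref{liftunit}, for all large $k$ there is an $(R,\eps)$-representation $y$ in $B_k^+$ with
\[
2\sum_{s\in S}\|\beta_k(y_s)-s\|<\kappa/4 .
\]
Let $\pi$ be an irreducible representation of $G$ of finite dimension $m$. Then $y\otimes\bar\pi$ is an $(R,\eps)$-representation in $M_m(B_k^+)$. Hence the spectral projection $p_\pi$ of $\Delta(y\otimes\bar\pi)$ for the interval $[0,\kappa/2]$ belongs to $M_m(B_k^+)$.

Let $\sigma$ be another finite-dimensional irreducible representation. The image of $\Delta(y\otimes\bar\pi)$ under $\sigma\circ\beta_k$ is within $\kappa/4$ of $\Delta(\sigma\otimes\bar\pi)$, whose spectrum lies in $\{0\}\cup[2\kappa,\infty)$. By Weyl's inequality for eigenvalues, the rank of the image of $p_\pi$ is the dimension of the space of invariant vectors of $\sigma\otimes\bar\pi$. This is $1$ if $\sigma\cong\pi$, and $0$ otherwise. The classes $[p_\pi]$ are therefore linearly independent in $K_0(B_k^+)\cong K_0(B_k)\oplus\Z$.
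\end{proof}

\begin{theorem}
Suppose that $C^*(\SL_5(\Z))=\varinjlim B_k$ with every $B_k$ separable. Then for all large $k$ the algebra $B_k$ lies outside $\Lloc$, and $K_0(B_k)$ has infinite rank. In particular, a positive solution of Blackadar's problem would require a semiprojective $C^*$-algebra with both of these properties.
\end{theorem}

\begin{proof}
Use the Kazhdan extension of Lemma~\ref{heis}. By Lemma~\ref{groups} and Proposition~\ref{permanence}, the algebra $B_k$ is obstructed for all large $k$, and so it is not in $\Lloc$ by the proof of Theorem~\ref{main}. The group $\SL_5(\Z)$ is infinite and residually finite and has property (T). Hence Proposition~\ref{rank} gives the second assertion.
\end{proof}

\end{document}
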